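\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}

\title[The complexity of the theory of $\Q_p$]{Cell decomposition and the complexity of the theory of $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first-order theory of a $p$-adic field is decidable in doubly exponential space, and that it is polynomial-time equivalent to Presburger arithmetic. The proof rests on a form of cell decomposition in which each quantifier raises the degrees of the polynomials involved only polynomially. We also obtain quantifier elimination with doubly exponential degrees, which is optimal, and a triply exponential bound for the exceptional primes in the Ax--Kochen principle.
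\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the cost of deciding first-order statements about the $p$-adic numbers, by means of a quantitative version of cell decomposition. We will establish the following result, whose precise form is Theorem \ref{thm:main}.

\begin{theorem*}
The first-order theory of a $p$-adic field is decidable in doubly exponential space, and it is polynomial-time equivalent to Presburger arithmetic.
\end{theorem*}

Informally, all of the difficulty of $\Q_p$ is already present in its value group. The reason is geometric. Projecting a semi-algebraic set along one coordinate raises the degrees of the polynomials needed to describe it only polynomially, just as it does over the reals. The congruences which appear in the value group do have exponentially large moduli, but these never feed back into the degrees.

\medskip

The theory of $\Q_p$ was shown to be decidable by Ax and Kochen \cite{AK} and by Ershov \cite{Er}. Cohen \cite{Coh} gave a primitive recursive decision procedure. Denef \cite{Den} developed Cohen's method into a cell decomposition theorem, which implies Macintyre's quantifier elimination \cite{Mac} and underlies much of $p$-adic integration (see the survey \cite{Clu}).

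Over the reals, Collins' cylindrical decomposition \cite{Col} runs in doubly exponential time. In the $p$-adic case, linear problems were treated by Weispfenning \cite{Wei}, and cylindrical algorithms for the full theory were studied by Dubhashi \cite{Dub} and Egidi \cite{Eg93,Eg98}. A doubly exponential space bound was announced in \cite{Eg93}. However, the detailed analysis in \cite{Eg98} argues against the expectation that this method gives an elementary bound at all, that is, a tower of exponentials of fixed height. To the best of our knowledge, the existence of an elementary decision procedure has remained open.

\medskip

Our starting point is the clustered cell decomposition of Chambille, Cubides Kovacsics and Leenknegt \cite{CCL}, in which the center of a cell is picked from a definable set instead of being given by a function. They were led to this by the absence of Skolem functions in $P$-minimal structures. In $\Q_p$ such functions exist, but constructing them is expensive: the classical proofs lower the degree in the last variable step by step, and each step enlarges the degrees in the other variables. We therefore take as a center any nearest point in a finite set of roots, and we move it from one fiber to another in a single step, using a resultant. We borrow this point of view from \cite{CCL}, but use none of its results.

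Several other ingredients are classical. Roots of derivatives serve as centers in \cite{Coh,Den,Fle}, and a $p$-adic version of Thom's lemma appears in \cite{SvdD}. Our resultant is the $u$-resultant of elimination theory. Bounding quantifiers through a back-and-forth argument is the method of Ferrante and Rackoff \cite{FR}. The main new points are the transfer of a center in Section \ref{sec:center} and the codes of Section \ref{sec:codes}.

\subsection{Notations and preliminary definitions}

Let $K$ be a henselian valued field with value group $\Z$, valuation $\ord$, valuation ring $\cO_K$ and a fixed uniformizer $\pi$. The valuation extends uniquely to the algebraic closure $\overline K$, and is preserved by all automorphisms over $K$. For $x\in K^\times$, we let $\ac_m(x)$ be the class of $x\pi^{-\ord x}$ modulo $\pi^m$, and we put
\[
Q_{n,m}:=\{x\in K^\times \mid \ord x\equiv 0 \bmod n,\ \ac_m(x)=1\}.
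\]
For $x,y\in\overline K$ and $m\geqslant0$, we write $x\approx_m y$ if $x=y=0$ or $\ord(x-y)>\ord x+m$. This is an equivalence relation. If $F$ is a polynomial over $\overline K$, then $\ord F$ denotes the least valuation of a coefficient, so that $\ord(FG)=\ord F+\ord G$. The derivatives $f^{[i]}$ of a polynomial $f$ with respect to $Y$ are defined by $f(Y+U)=\sum_i f^{[i]}(Y)U^i$. Roots are always counted with multiplicity.

\medskip

For a polynomial $P$ over $\Z$, let $\|P\|$ be the sum of the absolute values of its coefficients. The \emph{size} of $P$ is the maximum of its total degree and $\log_2\|P\|$, and the zero polynomial has size $0$. In a given set of variables there are finitely many polynomials of bounded size. The size of a product is at most the sum of the sizes, and a sum of $k$ polynomials of size at most $D$ has size at most $D+\log_2k$. Taking a coefficient with respect to some of the variables does not increase the size, and passing from $f$ to $f^{[i]}$ at most doubles it.

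We use resultants in the following way. Let $g(X,Y)$ and $G(X,Y)$ have size at most $D$ and $E$ respectively, where $G$ may involve further variables. Suppose that $g(a,Y)$ has degree $d\geqslant1$. Delete from $g$ the terms of degree greater than $d$ in $Y$, regard $G$ as having some degree between $\deg_YG$ and $E$ in $Y$, and let $\Res(g,G)$ be the Sylvester determinant. Then
\[
\Res(g,G)(a)=\kappa\prod_{g(a,y)=0}G(a,y),
\]
where $\kappa\neq0$ is a power of the leading coefficient of $g(a,Y)$. The same holds at every $a'$ for which $g(a',Y)$ has degree $d$. The determinant has at most $E$ rows coming from $g$ and at most $D$ rows coming from $G$. Hence $\|\Res(g,G)\|\leqslant\|g\|^E\|G\|^D$, and similarly for the degree, so
\begin{equation}\label{eq:res}
\Res(g,G)\text{ has size at most }2DE.
\end{equation}

\subsection{Equivalent tuples}

We will compare tuples from two fields $K$ and $K'$ as above, with uniformizers $\pi$ and $\pi'$. Fix an integer $\eps\geqslant0$. From now on, $D$ denotes an integer with $D\geqslant\max\{2,\eps\}$.

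\begin{definition}
The fields $K$ and $K'$ are \emph{$D$-close} if $\ord k\leqslant\eps k$ holds in both fields for all integers $1\leqslant k\leqslant D$, and we have fixed a ring isomorphism $\cO_K/\pi^{\eps D+1}\to\cO_{K'}/\pi'^{\,\eps D+1}$ sending $\pi$ to $\pi'$. We identify these two rings, and their quotients.
\end{definition}

There are two examples to keep in mind. A $p$-adic field is $D$-close to itself for every $D$, if $\eps$ is its ramification index. The fields $\Q_p$ and $\F_p((t))$ are $D$-close with $\eps=0$, provided that $p>D$.

For $u,u'\in\Q$ and $L\geqslant0$, write $u\sim_Lu'$ if $u=u'$, or both are greater than $L$, or both are less than $-L$.

\begin{definition}\label{def:equiv}
Let $K$ and $K'$ be $D$-close, $a\in K^n$ and $a'\in K'^n$. We write $a\equiv_Da'$ if the following holds for all $P,Q\in\Z[X_1,\dots,X_n]$ of size at most $D$.
\begin{itemize}
\item[(E1)] $P(a)=0$ if and only if $P(a')=0$.
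\item[(E2)] If $P(a)\neq0$, then $\ac_{\eps D+1}P(a)=\ac_{\eps D+1}P(a')$ and $\ord P(a)\equiv\ord P(a')\bmod D!$.
\item[(E3)] If $P(a)Q(a)\neq0$, then $\ord(P/Q)(a)\sim_{D!}\ord(P/Q)(a')$.
\end{itemize}
\end{definition}

This relation becomes finer as $D$ grows. When $K=K'$ is a $p$-adic field, it is an equivalence relation on $K^n$ with finitely many classes, all of which are semi-algebraic. The next observation will be used twice.

\begin{lemma}\label{lem:ratio}
Let $K$ and $K'$ be $D$-close and let $m\leqslant\eps D$. Let $u_i\in K^\times$ and $u_i'\in K'^\times$ be finitely many elements such that $\ac_{m+1}u_i=\ac_{m+1}u_i'$ and $\ord(u_i/u_j)\sim_m\ord(u_i'/u_j')$ for all $i,j$. If $u_j$ has the least valuation among the $u_i$, then $u_i/u_j$ and $u_i'/u_j'$ are integral and have the same class modulo $\pi^{m+1}$.
\end{lemma}

\begin{proof}
Either both quotients have valuation greater than $m$, or they have the same nonnegative valuation and the same angular component.
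\end{proof}

The paper is organized in the following way. Section \ref{sec:revisited} describes our choice of centers, and Section \ref{sec:center} shows how to transfer a center between equivalent tuples. In Section \ref{sec:cell} we transfer a whole cell, and deduce bounds for quantifier elimination, cell decomposition and the Ax--Kochen principle. Section \ref{sec:codes} provides short descriptions for the $p$-adic numbers over which a quantifier needs to range. The decision procedure is given in Section \ref{sec:decision}, which ends with some remarks and a question.

\section{Centers revisited}\label{sec:revisited}

Throughout this section we assume that $\ord k\leqslant\eps k$ for $1\leqslant k\leqslant D$. In particular $D!\neq0$ in $K$, and $\ord(D!)\leqslant\eps D^2$.

\begin{definition}
For $a\in K^n$, let $Z_D(a)$ be the set of all roots in $K$ of the nonzero polynomials $g(a,Y)$, where $g\in\Z[X,Y]$ has size at most $2D$. This set is finite and contains $0$. A \emph{center for $b\in K$ over $a$} is an element $c\in Z_D(a)$ for which $\ord(b-c)$ is maximal.
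\end{definition}

We will show that there is little cancellation in a Taylor expansion around a center. The existence of some bound is classical. What matters for us is that it is polynomial in $D$.

\begin{proposition}\label{prop:cancel}
Let $c$ be a center for $b$ over $a$, and suppose that $\delta:=b-c\neq0$. If $f$ has size at most $D$ and $f(a,Y)\neq0$, then
\[
\ord f(a,b)\leqslant\min_i\ord\bigl(f^{[i]}(a,c)\,\delta^i\bigr)+2\eps D^3 .
\]
\end{proposition}

\begin{lemma}\label{lem:nearer}
Let $f\in K[Y]$ be nonzero of degree at most $D$, and let $b\in K$, $\gamma\in\Z$. Suppose that $f$ has a root $z\in\overline K$ with $\ord(z-b)>\gamma+2\eps D^2$. Then some nonzero $f^{[i]}$ has a root $c\in K$ with $\ord(c-b)>\gamma$.
\end{lemma}

\begin{proof}
We may assume that $b=0$. For $0\leqslant j\leqslant D$, let $k_j$ be the number of roots of $f$ of valuation greater than $\gamma+2\eps Dj$. As $D\geqslant k_0\geqslant\dots\geqslant k_D\geqslant1$, there is a $j$ with $k_j=k_{j+1}=:k$. Put $\rho:=\gamma+2\eps Dj$.

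Up to a constant, $f(\pi^\rho U)$ is the product of $k$ factors $U-x$ with $\ord x>2\eps D$, and of factors $1-xU$ with $\ord x\geqslant0$. Dividing by the coefficient of $U^k$, we obtain $F\in\cO_K[U]$ whose coefficient of $U^{k-1}$ has valuation greater than $2\eps D\geqslant2\ord k$. This coefficient is the value of $F^{[k-1]}$ at $0$, and the derivative of $F^{[k-1]}$ at $0$ is $k$. By Hensel's lemma, $F^{[k-1]}$ has a root in $K$ of positive valuation. Multiplying it by $\pi^\rho$ gives the required root of $f^{[k-1]}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
Put $\gamma:=\ord\delta$. By Lemma \ref{lem:nearer} and the choice of $c$, every root $z$ of $f(a,Y)$ satisfies $\ord(b-z)\leqslant\gamma+2\eps D^2$. The minimum in the statement is the valuation of the polynomial $f(a,c+\delta U)$, which is a constant times the product of the factors $c-z+\delta U$. Such a factor has valuation $\min\{\ord(b-z),\gamma\}$, and its value at $U=1$ is $b-z$. Hence each of the at most $D$ factors contributes at most $2\eps D^2$ to the difference.
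\end{proof}

We also need a way to tell roots apart, and to recognize those which lie in $K$.

\begin{lemma}\label{lem:thom}
Let $f\in K[Y]$ be nonzero of degree at most $D$, let $y,z\in\overline K$ be roots of $f$, and let $m\geqslant\eps D^2$.
\begin{itemize}
\item[(i)] If $f^{[i]}(y)\approx_mf^{[i]}(z)$ for all $i$, then $y=z$.
\item[(ii)] If for every $i$ there is $x_i\in K$ with $f^{[i]}(y)\approx_mx_i$, then $y\in K$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), suppose that $y\neq z$ and put $F(U):=f(y+(z-y)U)$. The coefficients of $U^i$ in $F(U)$ and $F(U+1)$ are $f^{[i]}(y)(z-y)^i$ and $f^{[i]}(z)(z-y)^i$. Hence
\[
\ord\bigl(F(U+1)-F(U)\bigr)>\ord F+m.
\]
Since $F(0)=0$, it follows that $\ord F(j)>\ord F+m$ for $j=0,\dots,D$. The denominators in Lagrange's interpolation formula for these nodes divide $D!$. We get $\ord F>\ord F+m-\ord(D!)$, which is absurd.

For (ii), part (i) shows that $y$ is fixed by every automorphism of $\overline K$ over $K$. Since $D!\neq0$ in $K$, it is also separable over $K$.
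\end{proof}

\section{Transferring a center}\label{sec:center}

This section is devoted to the following proposition, which is the heart of the paper.

\begin{proposition}\label{prop:center}
Let $K$ and $K'$ be $D^{11}$-close, and suppose that $a\equiv_{D^{11}}a'$. Let $c\in K$ be a root of $g(a,Y)\neq0$, where $g$ has size at most $D/2$. Then there is $c'\in K'$ such that $(a,c)\equiv_D(a',c')$.
\end{proposition}

The valuation of any $h(a,c)$ is a slope of a Newton polygon over $\Z[a]$, so it is determined by $a$ up to a denominator of at most $D$. We will have to combine many such valuations, and the least common multiple of their denominators would be too large. The next lemma shows that a single small denominator suffices.

\begin{lemma}\label{lem:denominator}
Let $a\in K^n$, and let $c\in\overline K$ be a root of $g(a,Y)\neq0$, where $g$ has size at most $D$. There is an integer $1\leqslant k\leqslant D$ with the following property. For every $h$ of size at most $D$ with $h(a,c)\neq0$, there are $P_h,Q_h\in\Z[X]$ of size at most $16D^4$, nonzero at $a$, such that
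\[
k\ord h(a,c)=\ord(P_h/Q_h)(a).
\]
\end{lemma}

\begin{proof}
Let $y_1=c,y_2,\dots,y_d$ be the roots of $g(a,Y)$, and let $\cH$ be the finite set of all $h$ as in the statement. For a polynomial $h$ with $h(a,c)\neq0$, put
\[
\Delta_i(h):=\ord h(a,y_i)-\ord h(a,c)\in\Q\cup\{\infty\}.
\]
Let $I$ be the set of those $i$ for which $\Delta_i(h)\neq0$ for some $h\in\cH$, and put $k:=d-|I|\geqslant1$. For each $i\in I$, choose $h_i\in\cH$ such that $|\Delta_i(h_i)|$ is maximal.

We claim that there are exponents $1\leqslant N_j\leqslant3d$ such that $\mu:=\prod_{j\in I}h_j^{N_j}$ satisfies
\[
\Delta_i(\mu h)\neq0\qquad\text{for all }i\in I\text{ and }h\in\cH.
\]
If $\Delta_i(h_i)=\infty$, then the condition for $i$ holds for any exponents. Otherwise $\Delta_i$ is finite on $\cH$, and it is enough to have $|\Delta_i(\mu)|>|\Delta_i(h_i)|$. When the other exponents are fixed, this inequality fails for at most three values of $N_i$. So each $i\in I$ excludes at most a fraction $1/d$ of all choices. Since $|I|<d$, the claim follows.

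Now let $h\in\cH$. Exactly $k$ roots of the polynomial $\Res(g,Z-\mu h)(a)\in K[Z]$ have valuation $\ord(\mu h)(a,c)$, namely those indexed by $i\notin I$. By the Newton polygon, $k\ord(\mu h)(a,c)$ is the valuation of a quotient of two of its coefficients. Since $Z-\mu h$ has size at most $4D^3$, these coefficients are values of polynomials of size at most $8D^4$, by \eqref{eq:res}. Apply this to $h$ and to $1\in\cH$, and subtract.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:center}]
Put $m:=\eps D^{11}$ and $M:=(D^{11})!$. Divide the polynomials $h\in\Z[X,Y]$ of size at most $D$ into the set $\cH$ of those with $h(a,c)\neq0$, and the set $\cH_0$ of those with $h(a,c)=0$. By (E1), the polynomials $g(a,Y)$ and $g(a',Y)$ have the same degree $d$. Call a root $y$ of $g(a,Y)$ \emph{good} if $h(a,y)=0$ for all $h\in\cH_0$, and define good roots of $g(a',Y)$ in the same way. Note that $c$ is good.

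\medskip\noindent\emph{Step 1: a form which factors over the good roots.}
Introduce a variable $T_h$ for each $h\in\cH\cup\cH_0$, and put $R:=\Res(g,\sum_hT_hh)$, where the sum is regarded as having degree $D$ in $Y$. Then $R$ is homogeneous of degree $d$ in $T$, so any one monomial involves at most $D$ of the variables $T_h$. Setting the others equal to zero and using \eqref{eq:res}, we see that its coefficient has size at most $4D^2$. By (E1), the same monomials occur in $R(a,T)$ and in $R(a',T)$.

Up to a nonzero constant, $R(a,T)$ is the product of the linear forms $\sum_hT_hh(a,y)$ over the roots $y$. The roots which are not good are exactly those whose form involves the variables $T_h$ with $h\in\cH_0$. Among the monomials in these variables which occur in $R(a,T)$, choose one of maximal degree, and let $\Phi=\sum_\alpha\Phi_\alpha(X)T^\alpha$ be its coefficient in $R$. Then
\begin{equation}\label{eq:chow}
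\Phi(a,T)=\kappa\prod_{y\text{ good}}\ \sum_{h\in\cH}T_h\,h(a,y)
\end{equation}
with $\kappa\neq0$, and the analogous formula holds for $a'$.

\medskip\noindent\emph{Step 2: predicting the values at $c'$.}
Take $k$, $P_h$ and $Q_h$ from Lemma \ref{lem:denominator}, with $P_1=Q_1=1$. For $h\in\cH$ put
\[
z_h:=h(a,c),\qquad w_h:=\ord z_h,\qquad w_h':=\tfrac1k\ord(P_h/Q_h)(a').
\]
By (E2) we have $kw_h'\equiv kw_h\bmod M$. As $k\cdot D!$ divides $M$, the number $w_h'$ is an integer congruent to $w_h$ modulo $D!$. Choose $z_h'\in K'$ with $\ord z_h'=w_h'$ and $\ac_{m+1}z_h'=\ac_{m+1}z_h$, taking $z_1'=1$.

For each $\alpha$ with $\Phi_\alpha(a)\neq0$, put $u_\alpha:=\Phi_\alpha(a)z^{-\alpha}$ and $u_\alpha':=\Phi_\alpha(a')z'^{-\alpha}$. These have the same image under $\ac_{m+1}$. Moreover, $k\ord(u_\alpha/u_\beta)$ and $k\ord(u_\alpha'/u_\beta')$ are the valuations, at $a$ and at $a'$, of
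\[
\frac{\Phi_\alpha^k\prod_hP_h^{\beta_h}Q_h^{\alpha_h}}{\Phi_\beta^k\prod_hP_h^{\alpha_h}Q_h^{\beta_h}}.
\]
The numerator and the denominator have size at most $4D^3+32D^5\leqslant D^{11}$. Since $M/k\geqslant m$, condition (E3) shows that Lemma \ref{lem:ratio} applies. So if $u_\beta$ has the least valuation, then the polynomials
\[
\Psi:=\sum_\alpha\frac{u_\alpha}{u_\beta}V^\alpha\qquad\text{and}\qquad\Psi':=\sum_\alpha\frac{u'_\alpha}{u'_\beta}V^\alpha,
\]
in new variables $(V_h)_{h\in\cH}$, have valuation $0$ and agree modulo $\pi^{m+1}$.

\medskip\noindent\emph{Step 3: finding $c'$.}
Up to a constant, $\Psi$ is obtained from \eqref{eq:chow} by substituting $T_h=V_h/z_h$. The factor which belongs to $c$ becomes $\sum_hV_h$. Hence, if $F\mapsto F^\circ$ denotes the substitution $V_1=-\sum_{h\neq1}V_h$, then $\Psi^\circ=0$. It follows that $\ord\Psi'^\circ>m$.

On the other hand, $\Psi'$ is a constant times the product, over the good roots $y$ of $g(a',Y)$, of the forms
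\[
\ell_y:=\sum_{h\in\cH}\frac{h(a',y)}{z_h'}V_h,\qquad\text{for which}\qquad\ell_y^\circ=\sum_{h\neq1}\Bigl(\frac{h(a',y)}{z_h'}-1\Bigr)V_h.
\]
Therefore $\sum_y(\ord\ell_y^\circ-\ord\ell_y)>m$, and some good root $c'$ satisfies $\ord\ell_{c'}^\circ>\ord\ell_{c'}+m/D$. The coefficient of $V_1$ in $\ell_{c'}$ is $1$, so $\ord\ell_{c'}\leqslant0$. If this valuation were negative, it would equal $\ord\ell_{c'}^\circ$. So it is zero, and we conclude that
\begin{equation}\label{eq:values}
h(a',c')\approx_{m/D}z_h'\quad\text{for }h\in\cH,\qquad h(a',c')=0\quad\text{for }h\in\cH_0.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
All derivatives $g^{[i]}$ lie in $\cH\cup\cH_0$, and $m/D\geqslant\eps D^2$. By \eqref{eq:values} and Lemma \ref{lem:thom}(ii), $c'$ lies in $K'$. Conditions (E1) and (E2) for $(a,c)$ and $(a',c')$ follow from \eqref{eq:values} and the choice of $z_h'$. Finally, for $h,f\in\cH$, the numbers $k(w_h-w_f)$ and $k(w_h'-w_f')$ are the valuations of $P_hQ_f/(Q_hP_f)$ at $a$ and at $a'$. As $M/k\geqslant D!$, this gives (E3).
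\end{proof}

\section{Transferring a cell}\label{sec:cell}

Combining the two previous sections, we obtain a back-and-forth theorem with polynomial loss. We have made no attempt to lower the exponent.

\begin{theorem}\label{thm:backforth}
Let $K$ and $K'$ be $D^{66}$-close, and suppose that $a\equiv_{D^{66}}a'$. Then for every $b\in K$ there is $b'\in K'$ such that $(a,b)\equiv_D(a',b')$.
\end{theorem}

In the next definition and the two lemmas following it, we assume that $(a,c)\equiv_{D^6}(a',c')$, and we put $L:=D!+3\eps D^3$.

\begin{definition}\label{def:match}
A \emph{threshold} is a pair $(\theta,\theta')$ of the form
\[
\theta=\tfrac1j\ord(h_1/h_2)(a,c),\qquad\theta'=\tfrac1j\ord(h_1/h_2)(a',c'),
\]
where $1\leqslant j\leqslant D$, and $h_1,h_2$ have size at most $2D$ and are nonzero at $(a,c)$. Elements $\delta\in K^\times$ and $\delta'\in K'^\times$ \emph{match} if they have the same image under $\ac_{3\eps D^3+1}$, their valuations are congruent modulo $D!$, and
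\[
\ord\delta-\theta\sim_L\ord\delta'-\theta'\qquad\text{for every threshold }(\theta,\theta').
\]
\end{definition}

\begin{lemma}\label{lem:transport}
If $c$ is a center for $c+\delta$ over $a$, and $\delta$ and $\delta'$ match, then $(a,c+\delta)\equiv_D(a',c'+\delta')$.
\end{lemma}

\begin{proof}
Put $b:=c+\delta$ and $b':=c'+\delta'$. For $f$ of size at most $D$, call $t_i:=f^{[i]}(a,c)\delta^i$ and $t_i':=f^{[i]}(a',c')\delta'^i$ the \emph{terms} of $f$. Their sums are $f(a,b)$ and $f(a',b')$. Corresponding terms vanish simultaneously, and otherwise they have the same image under $\ac_{3\eps D^3+1}$ and congruent valuations modulo $D!$.

Let $t,s$ be two nonzero terms, possibly of different polynomials. Then
\begin{equation}\label{eq:terms}
\ord(t/s)\sim_L\ord(t'/s').
\end{equation}
Indeed, if they involve the same power of $\delta$, this follows from (E3). If not, the two sides are $\pm j(\ord\delta-\theta)$ and $\pm j(\ord\delta'-\theta')$ for some threshold and some $j\geqslant1$.

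If all terms of $f$ vanish, then $f(a,b)=0=f(a',b')$. Otherwise, let $t$ be a term of $f$ of least valuation. By \eqref{eq:terms} and Lemma \ref{lem:ratio}, the elements $f(a,b)/t$ and $f(a',b')/t'$ are integral and agree modulo $\pi^{3\eps D^3+1}$. By Proposition \ref{prop:cancel}, the first has valuation $\nu_f\leqslant2\eps D^3$. So the second also has valuation $\nu_f$, and both have the same image under $\ac_{\eps D+1}$. This proves (E1) and (E2). Condition (E3) follows from \eqref{eq:terms}, because the corrections $\nu_f$ are the same on both sides and lie between $0$ and $L-D!$.
\end{proof}

\begin{lemma}\label{lem:match}
Every $\delta\in K^\times$ matches some $\delta'\in K'^\times$. One can choose $\delta'$ such that $|\ord\delta'-\theta'|\leqslant L+D!$ for some threshold $(\theta,\theta')$.
\end{lemma}

\begin{proof}
By (E2), every threshold satisfies $\theta'-\theta\in D!\,\Z$. The difference of two thresholds is $1/(j_1j_2)$ times the valuation of a quotient of polynomials of size at most $4D^2$. Since $(D^6)!/D^2\geqslant2L+D!$, condition (E3) gives
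\begin{equation}\label{eq:thresholds}
\theta_1-\theta_2\sim_{2L+D!}\theta_1'-\theta_2'.
\end{equation}

Put $\gamma:=\ord\delta$, and choose a threshold for which $\theta$ is nearest to $\gamma$. If $|\gamma-\theta|\leqslant L+D!$, put $\gamma_0:=\gamma$. Otherwise, move $\gamma$ towards $\theta$ in steps of $D!$, until we reach a point $\gamma_0$ with $L<|\gamma_0-\theta|\leqslant L+D!$. In both cases $\gamma-\theta_1\sim_L\gamma_0-\theta_1$ for every threshold. Now let $\gamma':=\gamma_0+\theta'-\theta$. This is an integer congruent to $\gamma$ modulo $D!$, and \eqref{eq:thresholds} shows that $\gamma_0-\theta_1\sim_L\gamma'-\theta_1'$ for every threshold. Take for $\delta'$ any element of valuation $\gamma'$ with the right angular component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:backforth}]
Let $c$ be a center for $b$ over $a$. It is a root of some $g(a,Y)\neq0$ with $g$ of size at most $2D\leqslant D^6/2$. Proposition \ref{prop:center}, applied with $D^6$ in place of $D$, gives $c'$ with $(a,c)\equiv_{D^6}(a',c')$. If $b=c$, take $b':=c'$. Otherwise apply Lemmas \ref{lem:match} and \ref{lem:transport} to $\delta:=b-c$.
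\end{proof}

\subsection{Bounds for definable sets}

Say that a formula has \emph{type $(D,r)$} if its quantifier rank is at most $r$, and its atomic subformulas have the form $P=0$ or $\ord P\leqslant\ord Q$, with $P,Q$ of size at most $D$. Induction on $r$ gives the following.

\begin{corollary}\label{cor:formulas}
Let $\varphi$ have type $(D,r)$, and put $E:=D^{66^r}$. If $K$ and $K'$ are $E$-close and $a\equiv_Ea'$, then $K\models\varphi(a)$ if and only if $K'\models\varphi(a')$.
\end{corollary}

Taking $K=K'$, we obtain a quantitative form of Macintyre's theorem. Note that the bound does not depend on the number of free variables.

\begin{corollary}[Quantifier elimination]\label{cor:qe}
Let $K$ be a $p$-adic field with ramification index $\eps$, and put $E:=D^{66^r}$. Every formula of type $(D,r)$ is equivalent in $K$ to a Boolean combination of conditions
\[
P(x)=0,\qquad P(x)\in\lambda Q_{E!,\,\eps E+1},\qquad\ord P(x)\geqslant\ord Q(x)+j,
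\]
where $P,Q$ have size at most $E$, $\lambda\in K^\times$ and $|j|\leqslant E!+1$.
\end{corollary}

\begin{corollary}[Ax--Kochen principle]\label{cor:ak}
A sentence of type $(D,r)$ has the same truth value in $\Q_p$ and in $\F_p((t))$ for all primes $p>2^{D^{66^r}}$.
\end{corollary}

\begin{proof}
Take $\eps=0$ and $E:=D^{66^r}$. The two fields are $E$-close. A nonzero integer of size at most $E$ is a unit in both valuation rings, with the same residue, so the empty tuples are $\equiv_E$-equivalent.
\end{proof}

We also recover Denef's cell decomposition, with control on the degrees. By Corollary \ref{cor:formulas}, the next statement applies to every set defined without parameters.

\begin{corollary}[Cell decomposition]\label{cor:cells}
Let $K$ be a $p$-adic field with ramification index $\eps$, and let $A\subseteq K^n\times K$ be a union of $\equiv_D$-classes. Then $A$ is a finite disjoint union of cells
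\[
\{(a,b)\in S\times K\mid\alpha(a)\ \square_1\ \ord(b-\sigma(a))\ \square_2\ \beta(a),\quad b-\sigma(a)\in\lambda Q_{D!,\,3\eps D^3+1}\},
\]
where $\lambda\in K$, each $\square_i$ denotes $<$ or no condition, and $\alpha,\beta,\sigma$ are definable functions. The base $S$ is an $\equiv_{D^C}$-class, for an absolute constant $C$, and $\sigma(a)\in Z_D(a)$ for all $a\in S$.
\end{corollary}

\begin{proof}
Put $E:=D^{17}$. We first show that if $c\in Z_D(a)$ and $(a,c)\equiv_E(a,\tilde c)$, then $c=\tilde c$. Let $g$ witness that $c\in Z_D(a)$, and let $h$ be a derivative of $g$ with $h(a,c)\neq0$. Lemma \ref{lem:denominator}, applied with $4D$, gives $\ord(h^kQ_h/P_h)(a,c)=0$, where numerator and denominator have size at most $E$. By (E3) the same holds at $(a,\tilde c)$. Hence $h(a,c)\approx_{\eps E}h(a,\tilde c)$, and Lemma \ref{lem:thom}(i) applies.

Let $S$ be an $\equiv_{D^C}$-class, where $C:=17\cdot66^2$. By Theorem \ref{thm:backforth}, the same $\equiv_E$-classes of pairs $(a,c)$ with $c\in Z_D(a)$ occur over each $a\in S$. These classes are therefore the graphs over $S$ of definable functions $\sigma_1,\dots,\sigma_s$ which enumerate $Z_D(a)$. Applying the theorem twice, we see that the $\equiv_E$-class of $(a,\sigma_i(a),\sigma_j(a))$ is constant on $S$. In particular, so is $\ac_1(\sigma_i(a)-\sigma_j(a))$ for $i\neq j$.

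Fix $i$, and for $(a,b)\in S\times K$ put $\delta:=b-\sigma_i(a)$. Partition $S\times K$ according to whether $\delta=0$ and, if it is not, according to the following data:
\begin{itemize}
\item the coset of $\delta$ modulo $Q_{D!,\,3\eps D^3+1}$;
\item the $\sim_L$-class of $\ord\delta-\theta$, for each $\theta$ formed from $(a,\sigma_i(a))$ as in Definition \ref{def:match};
\item the sign of $\ord\delta-\ord(\sigma_i(a)-\sigma_j(a))$, for each $j\neq i$.
\end{itemize}
There are finitely many parts, and each is a cell with center $\sigma_i$. The data determine whether $i$ is the least index for which $\sigma_i(a)$ is a center for $b$. Keeping only the parts where this is so, and letting $i$ vary, we obtain a partition of $S\times K$. By Lemma \ref{lem:transport}, each of its cells lies in a single $\equiv_D$-class.
\end{proof}

\section{Codes for $p$-adic numbers}\label{sec:codes}

From here on $K=\Q_p$, $\pi=p$ and $\eps=1$. All constants implied by $O(\cdot)$ are absolute, and in particular independent of $p$.

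Lemma \ref{lem:match} suggests that a quantifier only needs to range over numbers $c+\lambda p^\gamma$, where $c$ is a center. However, $\gamma$ can be as large as $D!$, and writing out $p^\gamma$ would cost an extra exponential. We will therefore keep such powers in symbolic form. For $\gamma\in\Z^k$, write $p^\gamma:=(p^{\gamma_1},\dots,p^{\gamma_k})$, and let $T=(T_1,\dots,T_k)$.

\begin{definition}
A \emph{code of width $k$} is a triple $(\gamma,f,H)$, with $\gamma\in\Z^k$, $f\in\Z[T,Y]$ and $H\in\Z[T,U,Y]$, such that $f(p^\gamma,Y)$ is nonzero and has exactly one root $c\in\overline\Q_p$ for which $\ord H(p^\gamma,U,c)\geqslant0$. We call $c$ the \emph{value} of the code. A triple has \emph{size at most $S$} if $f$ and $H$ have size at most $S$, and $|\gamma_i|\leqslant2^S$ for all $i$.
\end{definition}

The value of a code is fixed by all automorphisms, so it lies in $\Q_p$. The purpose of this section is to show that codes provide enough witnesses (Proposition \ref{prop:witness}), and that one can compute with them (Proposition \ref{prop:evaluate}). We begin with sums of powers of $p$.

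\begin{lemma}\label{lem:sparse}
Let $P\in\Z[T]$ have size at most $S$, and let $\gamma\in\Z^k$. If $P(p^\gamma)\neq0$, then
\[
\ord P(p^\gamma)=\alpha\cdot\gamma+r,
\]
where $T^\alpha$ is a monomial of $P$ and $0\leqslant r\leqslant S$. Moreover, $\ord P(p^\gamma)\in\Z\cup\{\infty\}$ can be computed in polynomial time from $P$, $p$ and $\gamma$, all written in binary.
\end{lemma}

\begin{proof}
Write $P(p^\gamma)=\sum_in_ip^{e_i}$, with one term for each monomial and with $e_1\leqslant e_2\leqslant\cdots$. Let $w$ be its valuation, and let $j$ be maximal with $e_j\leqslant w$. The sum of the first $j$ terms also has valuation $w$, so it is a nonzero integer multiple of $p^w$. Its absolute value is at most $\|P\|p^{e_j}$. Hence $w-e_j\leqslant S$.

To compute $w$, look at the first term. If $n_1=0$, discard it. If it is the only term, or if $\ord n_1+e_1<e_2$, then its valuation is $w$. Otherwise $n_1p^{e_1-e_2}$ is an integer, which we add to $n_2$, discarding the first term. Repeat this process. The coefficients never exceed $\|P\|$ in absolute value, and if no term remains, then $w=\infty$.
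\end{proof}

\begin{lemma}\label{lem:code}
Let $S\geqslant\max\{2,\log_2p\}$ be an integer. Let $c\in\Q_p$ be a root of $f(p^\gamma,Y)\neq0$, where $\gamma\in\Z^k$, $|\gamma_i|\leqslant2^S$, and $f$ has size at most $S$. Then $c$ is the value of a code of width at most $3k+2$ and size at most $S^{O(1)}$.
\end{lemma}

\begin{proof}
Replacing $f$ by a derivative, we may assume that $c$ is a simple root. All $f^{[i]}$ then have size at most $D:=4S$. Write $h_i(Y):=f^{[i]}(p^\gamma,Y)$, let $I$ be the set of $i$ with $h_i(c)\neq0$, and put $w_i:=\ord h_i(c)\in\Z$ for $i\in I$.

By Lemmas \ref{lem:denominator} and \ref{lem:sparse}, there is a single integer $1\leqslant q\leqslant D$ such that
\[
qw_i=\alpha_i\cdot\gamma+r_i\qquad(i\in I),
\]
where $\alpha_i\in\Z^k$, $r_i\in\Z$ and $\sum_j|\alpha_{ij}|+|r_i|\leqslant S^{O(1)}$. Put $\eta_j:=\lfloor\gamma_j/q\rfloor$. Then $w_i-\alpha_i\cdot\eta$ is an integer of absolute value at most $S^{O(1)}$. So $p^{-w_i}$ is a monomial of degree at most $S^{O(1)}$ in the numbers $p^{\pm\eta_j}$ and $p^{\pm1}$. The same two lemmas, applied to the other roots $y$ of $h_0$, give an integer $0\leqslant W\leqslant2^{S^{O(1)}}$ which exceeds every finite value $\ord h_i(y)$.

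Put $m:=D^2$. For $i\in I$, choose an integer $0<\lambda_i<p^{m+1}$ congruent to $p^{-w_i}h_i(c)$ modulo $p^{m+1}$. Define
\[
E_i:=p^{-m-1}\bigl(p^{-w_i}h_i-\lambda_i\bigr)\quad(i\in I),\qquad E_i:=p^{-W}h_i\quad(i\notin I).
\]
All $E_i(c)$ are integral. Conversely, if $y$ is a root of $h_0$ and all $E_i(y)$ are integral, then $h_i(y)\approx_mh_i(c)$ for all $i$, so $y=c$ by Lemma \ref{lem:thom}(i). Hence we can take the exponents $(\gamma,\eta,-\eta,-1,-W)$, the polynomial $f$, and for $H$ the sum $\sum_{i\leqslant D}U^iE_i$, written in terms of the corresponding powers of $p$.
\end{proof}

Consider codes $(\gamma^{(i)},f_i,H_i)$ with values $a_i$, for $1\leqslant i\leqslant n$. We write them in disjoint sets of variables $T$, let $\gamma$ be the concatenation of the $\gamma^{(i)}$, and call its length $k$ the \emph{total width}. For the rest of this section, $S\geqslant\max\{2,\log_2p\}$ is an integer which bounds the product of size bounds $S_1,\dots,S_n\geqslant2$ for these codes.

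For a polynomial $G$ in $T,Y_1,\dots,Y_n$ and possibly further variables, let $\Nm(G)$ be obtained by taking successive resultants with $f_n(T,Y_n),\dots,f_1(T,Y_1)$. At $T=p^\gamma$, it is a nonzero constant times $\prod_yG(p^\gamma,y)$, where $y$ runs over all tuples in which $y_i$ is a root of $f_i(p^\gamma,Y)$. If $G$ has size at most $E\geqslant1$, then $\Nm(G)$ has size at most $2^nSE\leqslant S^2E$, by \eqref{eq:res}.

\begin{proposition}\label{prop:witness}
Let $a$ be as above and let $D\leqslant S$. For every $b\in\Q_p$, there is a code of width at most $3k+5$ and size at most $S^{O(1)}$ whose value $b'$ satisfies $(a,b)\equiv_D(a,b')$.
\end{proposition}

\begin{proof}
Let $c$ be a center for $b$ over $a$, and let $g$ witness that $c\in Z_D(a)$. At $T=p^\gamma$, the polynomial $\Nm(Z+g)$ is a constant times $\prod_y(Z+g(y,Y))$. Its lowest nonzero coefficient with respect to $Z$ is a constant times the product of those $g(y,Y)$ which are not identically zero. So $c$ is a root of some $f(p^\gamma,Y)\neq0$, where $f$ has size at most $S^{O(1)}$. If $b=c$, we are done by Lemma \ref{lem:code}.

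Otherwise, apply Lemmas \ref{lem:match} and \ref{lem:transport} with $(a',c')=(a,c)$. We obtain $(a,b)\equiv_D(a,b')$ for
\[
b'=c+\lambda p^{\gamma'},
\]
where $0<\lambda<p^{3D^3+1}$ is an integer and $\gamma'$ lies within $L+D!\leqslant2^{S^{O(1)}}$ of a threshold. To bound the thresholds, let $h$ have size at most $2D$, with $h(a,c)\neq0$. Then $h(a,c)$ is a nonzero root of the polynomial $\Res(f,\Nm(Z-h))(p^\gamma)\in\Q[Z]$, which is not identically zero. By Lemma \ref{lem:sparse} and the Newton polygon, $|\ord h(a,c)|\leqslant2^{S^{O(1)}}$. Hence $|\gamma'|\leqslant2^{S^{O(1)}}$.

Now $b'$ is a root of $f(T,Y-\lambda T_{k+1})$ at $(T,T_{k+1})=(p^\gamma,p^{\gamma'})$. This polynomial has size at most $S^{O(1)}$, so Lemma \ref{lem:code} applies with $k+1$ exponents.
\end{proof}

\begin{proposition}\label{prop:evaluate}
Suppose given $n$ triples of total width $k$, whose sizes are bounded as above, and a polynomial $P\in\Z[X_1,\dots,X_n]$ of size at most $S$. In deterministic time $S^{O(k+n+1)}$, one can decide whether the triples are codes and, if so, whether their values satisfy $P(a)=0$.
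\end{proposition}

\begin{proof}
Let $G=\kappa\prod_y(Z+B_y)$, where $\kappa\neq0$ and the $B_y$ are polynomials over $\overline\Q_p$ not involving $Z$. Let $N(G)$ be the number of $y$ with $\ord B_y\geqslant0$. Scale each factor to have valuation $0$, and reduce it to the residue field. The result involves $Z$ precisely when $\ord B_y\geqslant0$. Hence $N(G)$ is the largest exponent of $Z$ in a monomial of $G$ whose coefficient has the least valuation.

By Lemma \ref{lem:sparse}, we can find the degree of $f_i(p^\gamma,Y)$. The $i$-th triple is a code if and only if this degree is positive and $G:=\Res(f_i,Z+H_i)(p^\gamma)$ satisfies $N(G)=1$.

Next, evaluate
\[
\Nm\Bigl(Z+\sum_{i=1}^nV_iH_i(T,U,Y_i)+V_0P(Y_1,\dots,Y_n)\Bigr)
\]
at $T=p^\gamma$, and let $G$ be its leading coefficient with respect to $V_0$. Then $G$ is a nonzero constant times the product of $Z+\sum_iV_iH_i(p^\gamma,U,y_i)$, taken over the tuples $y$ with $P(y)=0$. The only tuple for which this sum is integral is $a$. So $P(a)=0$ if and only if $N(G)=1$.

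All resultants are computed over $\Z$, with $T$ as variables. They have size $S^{O(1)}$ and involve $O(k+n+1)$ variables, so they have $S^{O(k+n+1)}$ monomials. A division-free algorithm for determinants, such as \cite{Berk}, computes them within the stated time. The numbers $p^{\gamma_i}$ are never expanded, since we only need valuations of coefficients at $T=p^\gamma$, and these are given by Lemma \ref{lem:sparse}.
\end{proof}

\section{A decision procedure}\label{sec:decision}

We can now give the full statement of the main theorem. Sentences are written in the language of rings, with the connectives $\neg,\wedge,\vee$ and with numerals in binary. The valuation and the power predicates are definable in this language.

Let $\mathcal B$ be the class of problems which are decided, on inputs of length $\ell$, by an alternating Turing machine in time $2^{2^{\ell^{O(1)}}}$ with at most $\ell$ alternations. Berman \cite{Ber} proved that Presburger arithmetic is complete for $\mathcal B$ under polynomial-time many-one reductions (see also \cite{Haa}).

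\begin{theorem}\label{thm:main}
\leavevmode
\begin{itemize}
\item[(i)] There is an alternating Turing machine which, given a prime $p$ and a sentence $\varphi$ of length $\ell$, decides whether $\Q_p\models\varphi$ in time $(2\log_2p)^{2^{O(\ell)}}$, with at most $\ell$ alternations.
\item[(ii)] For fixed $p$, the theory of $\Q_p$ is decidable in space $2^{2^{O(\ell)}}$, and hence in triply exponential time.
\item[(iii)] For every $p$-adic field $K$, the theory of $K$ is complete for $\mathcal B$. In particular, it is decidable in doubly exponential space, and it is polynomial-time equivalent to Presburger arithmetic.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\varphi$ in prenex form $\mathsf Q_1x_1\cdots\mathsf Q_nx_n\,\psi$, with $n\leqslant\ell$. The polynomials in $\psi$ have size at most $2^\ell$. Let $D:=(2^\ell)^{66^n}$. By Corollary \ref{cor:formulas}, the truth value of each formula
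\[
\varphi_j(x_1,\dots,x_j):=\mathsf Q_{j+1}x_{j+1}\cdots\mathsf Q_nx_n\,\psi
\]
is constant on $\equiv_D$-classes.

Put $S_0:=\max\{D,\lceil\log_2p\rceil\}$ and $S_j:=S_{j-1}^C$, where $C$ is a large absolute constant. Let $A_j$ be the set of values of all codes of width at most $6^j$ and size at most $S_j$. Suppose that $a_i\in A_i$ for $i<j$. The codes for these elements have total width at most $k:=6+\dots+6^{j-1}$, and $3k+5\leqslant6^j$. Moreover $S_0S_1\cdots S_{j-1}\leqslant S_{j-1}^2$. So, if $C$ is large enough, Proposition \ref{prop:witness} shows that for every $b\in\Q_p$ there is $b'\in A_j$ with $(a,b)\equiv_D(a,b')$. In particular, $\varphi_j(a,b)$ and $\varphi_j(a,b')$ have the same truth value. It follows by downward induction on $j$ that
\[
\Q_p\models\varphi\quad\Longleftrightarrow\quad(\mathsf Q_1x_1\in A_1)\cdots(\mathsf Q_nx_n\in A_n)\ \psi(x_1,\dots,x_n).
\]

In round $j$, the machine guesses a triple of width at most $6^j$ and size at most $S_j$, existentially or universally according to $\mathsf Q_j$. If the triple is not a code, the machine rejects in the existential case and accepts in the universal case. After $n$ rounds it evaluates $\psi$. Both tasks are carried out with Proposition \ref{prop:evaluate}. The total time is at most $S_n^{O(6^n)}$, and $S_n=S_0^{C^n}$. This is at most $(2\log_2p)^{2^{O(\ell)}}$, which proves (i). Part (ii) follows, since alternating time is contained in deterministic space \cite{CKS}.

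For (iii), Krasner's lemma allows us to write $K=\Q_p[Y]/(F)$ with $F\in\Z[Y]$ monic. After introducing a variable for each subterm, a sentence about $K$ can thus be translated in polynomial time into a sentence about $\Q_p$. So the theory of $K$ lies in $\mathcal B$. Conversely, the valuation ring of $K$ is definable without parameters. Representing an integer by any element of that valuation reduces Presburger arithmetic to the theory of $K$ in polynomial time, and Berman's theorem completes the proof.
\end{proof}

\subsection{Final remarks}

The degree bound in Corollary \ref{cor:qe} is optimal up to the value of the constant $66$. Indeed, as in \cite{DH,Wei}, the curve $y=x^{2^{2^r}}$ is defined by a formula of type $(O(1),O(r))$. The conditions in the corollary are locally constant wherever their polynomials do not vanish. So any description of this curve must involve a nonzero polynomial which vanishes at infinitely many of its points, and such a polynomial has degree at least $2^{2^r}$.

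\medskip

Explicit bounds for the exceptional primes in the Ax--Kochen principle were first given by Brown \cite{Bro}. For a sentence of length $\ell$, Corollary \ref{cor:ak} gives the bound $2^{2^{2^{O(\ell)}}}$. As an example, consider Artin's problem of whether every form of degree $d\geqslant2$ in $d^2+1$ variables has a nontrivial zero. This holds in $\F_p((t))$ by Lang's theorem, and it is expressed by a sentence of type $(O(d^2),2^{O(d\log d)})$. It therefore holds in $\Q_p$ as soon as
\[
p>2^{2^{2^{2^{Cd\log d}}}},
\]
for an absolute constant $C$. Brown's bound for this problem is a tower of seven exponentials in $d$.

\medskip

Our method eliminates one variable at a time, and gains nothing when the quantifiers come in a single block. Over the reals, existential sentences can be decided in polynomial space \cite{Can}. This leaves us with the following problem.

\begin{question}
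Is the existential theory of $\Q_p$ decidable in polynomial space?
\end{question}

\end{document}
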